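# The sample complexity of convex multistage stochastic programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor in the exponent, how many scenarios are needed to solve a convex multistage stochastic program with arbitrarily dependent noise and stages coupled through their costs. The bounds hold for every horizon and are dimension-free. For long horizons and accuracy $\varepsilon$ per stage, the number of samples per decision is $\exp(\Theta(1/\varepsilon))$ for Lipschitz costs and $\exp(\Theta(1/\sqrt\varepsilon))$ for smooth costs. For smooth strongly convex costs with condition number $\kappa$ it is $(1/\varepsilon)^{\Theta(\sqrt\kappa)}$, so such problems have no curse of the horizon. We also show that every algorithm needs $\Omega_T(\delta^{-2T})$ samples to find a $\delta$-optimal first decision of a $(T+1)$-stage linear program in dimension $\delta^{-4}$. This proves, in the sampling model, the intractability that Shapiro and Nemirovski argued for in 2005.

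## 1. Introduction

### 1.1 The problem

A scenario tree has stages $0,\dots,T$, with $T\ge1$. A node $v$ is a history of the noise, with parent $v^-$ and probability $p_v>0$. The tree is finite but arbitrarily large, and no independence is assumed.

Each node has a closed convex set $X_v$ in a Euclidean space and a convex cost $f_v(x,y)$. Here $x$ is the parent's decision (absent at the root) and $y$ is the node's own decision. We normalize so that $X_v$ contains $0$ and lies in the unit ball. A policy is a choice of $x_v\in X_v$ for all $v$. We minimize

$$F(x)=\sum_v p_v\Big[f_v(x_{v^-},x_v)+\frac\mu2|x_v|^2\Big].$$

Let $x^*$ be a minimizer and $F^*=F(x^*)$. Write $\nabla_1,\nabla_2$ for gradients in the two arguments of $f_v$. We study two classes.

- $\mathcal L$: $\mu=0$ and each $f_v$ is 1-Lipschitz.
- $\mathcal S_\mu$, for $0\le\mu\le1$: each $\nabla f_v$ is 1-Lipschitz and $|\nabla_1f_v(0,0)|\le1$.

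An algorithm follows a random path $v_0,v_1,\dots$ down the tree. At stage $t$ it sees $v_t$, inspects some nodes, and commits to a decision in $X_{v_t}$. For fixed internal randomness this defines a policy $x$.

For a given class, let $N(T,\varepsilon)$ be the least number of inspected nodes per stage that guarantees

$$\mathbb E F(x)-F^*\le\varepsilon(T+1)$$

on every instance, in every dimension.

Our upper bounds use *weak access*. At a known node the algorithm can sample a child, move to the parent, project onto $X_v$, and evaluate $\nabla f_v$ (for $\mathcal L$, a proximal map of $f_v$). Our lower bounds allow *strong access*. The algorithm knows the tree and its probabilities, may inspect any node, and then learns $f_v$ and $X_v$ completely. The theorems therefore hold in both models.

### 1.2 Previous results

For a $\delta$-optimal first decision, sample average approximation (SAA) uses about $\delta^{-2T}$ scenarios [1, 2]. Shapiro and Nemirovski [1] argued from this that multistage programs are "generically computationally intractable already when medium-accuracy solutions are sought." Reaiche [3] proved a comparable lower bound, but for SAA only. Lan and Zhou's stochastic approximation method [4] has the same exponent. Strong convexity halves that exponent, but it still grows linearly in $T$.

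Whether some other method escapes this growth is recorded as an open question in [5]. In 2026, Şen, Hu and Kuhn [6] set the goal of black-box methods with complexity $(1/\delta)^p$, with $p$ independent of $T$. They reached it for nests of conditional expectations, a different model. Hu, Krause and Kuhn [7] announced a polynomial bound for a class of programs that their abstract does not specify. Bounds polynomial in $T$ are known for low-dimensional Markov noise [5], and for independent noise with low-dimensional states [8].

For general noise, the best horizon-free bound we know is due to Zhang and Jaillet [9], whose formulation we use. Their cost per decision is $O(\min\{e^{C/\varepsilon^2},(C/\varepsilon)^{2T}\})$, and they also give an accelerated variant for smooth objectives. Cetin, Chen and Goldberg [10] independently obtained $\exp(\mathrm{poly}(1/\varepsilon))$ for packing problems.

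We know of no earlier bound for these classes that is polynomial in $1/\varepsilon$ uniformly in $T$. Nor do we know of a sample lower bound, exponential in $T$, that applies to all algorithms.

### 1.3 New results

Define $\Lambda(T,K)=T\log(1+K/T)$, and set

$$H=1,\quad K=\frac1\varepsilon\quad\text{for }\mathcal L;\qquad\quad H=\log\Big(e+\frac\mu\varepsilon\Big),\quad K=\frac H{\sqrt{\mu+\varepsilon}}\quad\text{for }\mathcal S_\mu .$$

**Theorem 1.** There are absolute constants $c_1,C_1,\varepsilon_0>0$ such that, for each class, all $T\ge1$ and all $0<\varepsilon\le\varepsilon_0$,

$$c_1\Big(\log\frac1\varepsilon+\Lambda(T,K)\Big)\le\log N(T,\varepsilon)\le C_1\Big(\log\frac1\varepsilon+\Lambda(T,K)\Big).$$

The upper bound also holds for the total number of oracle calls per stage. The lower bound holds in dimension at most $\varepsilon^{-4}$.

In particular:

| Costs | $\sup_T N(T,\varepsilon)$ |
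|---|---|
| Lipschitz | $\exp(\Theta(1/\varepsilon))$ |
| Smooth | $\exp(\Theta(1/\sqrt\varepsilon))$ |
| Smooth and strongly convex, $\varepsilon\le\mu^2$ | $(1/\varepsilon)^{\Theta(1/\sqrt\mu)}$ |

With strong convexity, each individual decision is accurate, including the first.

**Theorem 2.** For $\mathcal S_\mu$ with $\mu>0$ and any $\eta\in(0,1)$, there is an algorithm with $\mathbb E|x_{v_t}-x^*_{v_t}|^2\le\eta$ for every $t$. It makes $(2/(\mu\eta))^{O(1/\sqrt\mu)}$ oracle calls per decision, whatever the horizon and dimension.

Call a root decision *$\delta$-optimal* if it extends to a policy of cost at most $F^*+\delta$.

**Theorem 3.** Consider finding a $\delta$-optimal root decision for $\mathcal L$ with probability at least $2/3$.

(a) For $\delta\le1/64$, at least $(1024\,T\delta^2)^{-T}$ inspections are necessary, even in dimension $\delta^{-4}$. Conversely, $O_T(\delta^{-2T})$ suffice in any dimension.

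(b) For $\delta=1/64$, at least $2^{T/2}$ inspections are necessary, even in dimension $O(T^4)$.

The hard instances have polyhedral costs and feasible sets, so they are multistage linear programs with complete recourse.

Thus no bound of the form $C(T)\cdot\mathrm{poly}(\text{dimension},1/\delta)$ is possible for multistage linear programs.

### 1.4 The method

The upper bounds have parallels with the mechanism of Ni, Wang, Na, Shin and Anitescu [11] for deterministic graph-structured programs, and the proof of Theorem 2 uses their comparison argument. They compute a correction on overlapping subdomains and keep only the interior of each. Comparison with the subproblem that has exact boundary data shows that the error decays exponentially in the overlap. The error is also *relative*: it is proportional to the step, so a spare negative term in the descent inequality absorbs it.

Their analysis requires polynomial graph growth, which excludes scenario trees, and it involves no sampling. Exponential decay on scenario trees is known for linear-quadratic problems [12]. But decay alone is not enough here. A window of depth $\log(1/\varepsilon)$ with $\mathrm{poly}(1/\varepsilon)$ samples at each node has superpolynomial size.

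We therefore make the *sampling* error relative as well, by sampling gradient corrections. A recent correction then needs only a constant number of children. The spare terms in an accelerated descent inequality absorb the resulting variance.

We also use telescoping estimators from multilevel Monte Carlo [13, 14], the cancellation of variance against Bregman terms [15], and on-demand evaluation of iterates [9, 10]. The lower bounds use recursive secret sharing [16], with a stage-by-stage consistency check inspired by the sum-check protocol [17].

We use the following elementary facts. The function $\Lambda$ is nondecreasing in both arguments and concave in $K$, and $\Lambda(T,K)\le K$. For $\mathcal S_\mu$ we have $K\le\varepsilon^{-1/2}$, because $\log(e+s)\le\sqrt{1+s}$.

## 2. An accelerated method with relative sampling error

In this section the instance is in $\mathcal S_\mu$. We first describe the method as if it ran on the whole tree.

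Give policies the inner product $\langle x,y\rangle=\sum_vp_v\langle x_v,y_v\rangle$ and norm $\|\cdot\|$. Put

$$\Phi(x)=\sum_vp_vf_v(x_{v^-},x_v),\qquad G(x)_w=\nabla_1f_w(x_{w^-},x_w),$$

with $G(x)=0$ at the root. Then

$$\nabla\Phi(x)_v=\nabla_2f_v(x_{v^-},x_v)+\mathbb E[G(x)_w\mid w^-=v],$$

where the last term is absent at leaves.

Let $D(x,y)=\Phi(x)-\Phi(y)-\langle\nabla\Phi(y),x-y\rangle$. The Bregman divergence of a convex function $f$ with 1-Lipschitz gradient, at points $a,b$, lies between $\frac12|\nabla f(a)-\nabla f(b)|^2$ and $\frac12|a-b|^2$. Summing over nodes gives

$$\tfrac12\|G(x)-G(y)\|^2\le D(x,y)\le\|x-y\|^2.\tag{1}$$

**Parameters.** Let $A_0=0$ and $B_k=1+\mu A_k$. Define $a_k>0$ by

$$A_k=A_{k-1}+a_k,\qquad 8a_k^2=A_kB_{k-1}.$$

Thus $A_1=1/8$. Put $\tau_k=a_k/A_k$ and $\bar A_j=\max(A_j,1/8)$. The sample sizes are

$$m_{k,j}=\big\lceil(k-j)^2A_k/\bar A_j\big\rceil\qquad(0\le j<k).$$

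**Iteration.** Start from a policy $x^0=z^0$, which is $0$ unless stated otherwise. We use a standard form of Nesterov's method [18]:

$$\begin{aligned}
y^k&=(1-\tau_k)x^{k-1}+\tau_kz^{k-1},\\
z^k_v&=\operatorname{proj}_{X_v}\big((B_{k-1}z_v^{k-1}-a_kg^k_v)/B_k\big),\\
x^k&=(1-\tau_k)x^{k-1}+\tau_kz^k .
\end{aligned}$$

To define $g^k$, introduce the corrections

$$\Delta^0=G(y^1)=G(x^0),\qquad \Delta^j=G(y^{j+1})-G(y^j)\quad(j\ge1).$$

For each non-leaf $v$ and each $j<k$, draw $m_{k,j}$ fresh independent children $w(v,k,j,i)$ of $v$. Set

$$g^k_v=\nabla_2f_v(y^k_{v^-},y^k_v)+\sum_{j=0}^{k-1}\frac1{m_{k,j}}\sum_{i=1}^{m_{k,j}}\Delta^j_{w(v,k,j,i)}.\tag{2}$$

At leaves the sum is omitted. Call $v$ *free* if $X_v$ is not a single point.

**Proposition 4.** For every $J\ge1$,

$$A_J\big(\mathbb EF(x^J)-F^*\big)\le\frac12\|x^0-x^*\|^2+\frac{\sigma^2}{32},\qquad \sigma^2=\sum_{w:\,w^-\text{ free}}p_w|G(x^0)_w|^2 .$$

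*Proof.* At nodes that are not free, $g_v^k$ has no effect, so we may replace it by the exact gradient. Let $e^k=g^k-\nabla\Phi(y^k)$.

The samples of earlier iterations determine $y^1,\dots,y^k$ and $z^{k-1}$. Since $\sum_{j<k}\Delta^j=G(y^k)$, the error $e^k$ has conditional mean zero. Adding variances at each node gives

$$\mathbb E\|e^k\|^2\le\frac{\sigma^2}{m_{k,0}}+\sum_{j=1}^{k-1}\frac{\mathbb E\|\Delta^j\|^2}{m_{k,j}}.\tag{3}$$

*Descent.* Define

$$\mathcal E_k=A_k(F(x^k)-F^*)+\tfrac12B_k\|z^k-x^*\|^2,$$

$$S_k=B_{k-1}\|z^k-z^{k-1}\|^2,\qquad U_k=A_{k-1}D(x^{k-1},y^k).$$

Since $x^k-y^k=\tau_k(z^k-z^{k-1})$, inequality (1) gives

$$A_kD(x^k,y^k)\le S_k/8.\tag{4}$$

Let $\ell(x)=\Phi(y^k)+\langle\nabla\Phi(y^k),x-y^k\rangle+\frac\mu2\|x\|^2$, so that $F=\ell+D(\cdot,y^k)$. By convexity of $\ell$ and (4),

$$A_kF(x^k)\le A_{k-1}F(x^{k-1})-U_k+a_k\ell(z^k)+S_k/8.\tag{5}$$

The policy $z^k$ minimizes the $B_k$-strongly convex function

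$$a_k\big(\langle g^k,z\rangle+\tfrac\mu2\|z\|^2\big)+\tfrac12B_{k-1}\|z-z^{k-1}\|^2.$$

Comparing with $x^*$ and using $\ell(x^*)\le F^*$, we get

$$a_k\ell(z^k)+\tfrac12B_k\|z^k-x^*\|^2\le a_kF^*+\tfrac12B_{k-1}\|z^{k-1}-x^*\|^2-\tfrac12S_k+a_k\langle e^k,x^*-z^k\rangle.\tag{6}$$

Young's inequality gives

$$a_k\langle e^k,z^{k-1}-z^k\rangle\le S_k/4+A_k\|e^k\|^2/8,$$

and $\mathbb E\langle e^k,x^*-z^{k-1}\rangle=0$. Combining these with (5) and (6),

$$\mathbb E\,\mathcal E_k\le\mathbb E\,\mathcal E_{k-1}-\mathbb E\big[U_k+S_k/8\big]+\tfrac18A_k\mathbb E\|e^k\|^2.\tag{7}$$

*Absorbing the error.* For $j\ge1$, insert $G(x^j)$ into $\Delta^j$ and use (1) and (4):

$$A_j\|\Delta^j\|^2\le4A_jD(x^j,y^{j+1})+4A_jD(x^j,y^j)\le4\big(U_{j+1}+S_j/8\big).$$

Also $\sum_{k>j}A_k/m_{k,j}\le\bar A_j\sum_{i\ge1}i^{-2}\le2\bar A_j$. Hence (3) yields

$$\frac18\sum_{k=1}^JA_k\mathbb E\|e^k\|^2\le\frac{\sigma^2}{32}+\sum_{j=1}^{J-1}\mathbb E\big[U_{j+1}+S_j/8\big].$$

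When we sum (7) over $k$, its negative terms absorb the last sum. So $\mathbb E\,\mathcal E_J\le\mathcal E_0+\sigma^2/32$. ∎

**Lemma 5.** For $\varepsilon\le1$, let $J$ be the first index with $A_J\ge1/\varepsilon$. Then $J=O(K)$ and $A_J\le4/\varepsilon$.

*Proof.* We have

$$\sqrt{A_k}-\sqrt{A_{k-1}}\ge\frac{a_k}{2\sqrt{A_k}}\ge\frac16\sqrt{1+\mu A_{k-1}}.$$

Thus $A_k\ge k^2/36$ and $A_k\ge(1+\sqrt\mu/6)^2A_{k-1}$. If $\mu\le\varepsilon$, the first bound gives $J=O(K)$. Otherwise $A_k$ reaches $1/\mu$ within $\lceil6/\sqrt\mu\rceil$ steps, and reaches $1/\varepsilon$ within $O(H/\sqrt\mu)=O(K)$ more.

Finally, the AM–GM inequality gives $a_k\le A_k/2+B_{k-1}/16$. Hence $A_k\le3A_{k-1}+1$, and so $A_J\le4/\varepsilon$. ∎

## 3. Evaluation on overlapping windows

At stage $t$ the algorithm outputs $x^J_{v_t}$. It draws each sample $w(v,k,j,i)$ when first needed and stores it for later stages. Its decisions therefore have the same joint law as if all samples had been drawn in advance.

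**Lemma 6.** Let $b=\min(T,J)$. One value $x_v^J$ can be computed with

$$O\big(J^2A_J\,2^b(eJ/b)^{4b}\big)$$

oracle calls.

*Proof.* To *run a node to level $l$* means to compute its iterates $x^k,z^k$ for $k\le l$. Level 0 needs no work. Note that $\Delta^j_w$ depends only on the iterates up to level $j$ at $w$ and $w^-$. By (2), running $v$ to level $l\ge1$ therefore requires only:

- its parent, run to level $l-1$;
- each sampled child $w(v,k,j,i)$ with $j<k\le l$, run to level $j$.

Let $\mathcal T(v,l)$ be the tree obtained by expanding the second requirement recursively, with repetitions. Take these trees for $v$ at level $J$, for its parent at level $J-1$, and so on, for at most $J+1$ roots. Together they meet all requirements, because inside each tree a parent has a higher level than its children. We can thus perform the iterations in order on these vertices, with $O(J)$ calls per vertex.

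A vertex of level $l$ has at most

$$\sum_{k=j+1}^lm_{k,j}\le2(l-j)^3A_l/\bar A_j$$

children of level $j$. Along a path of length $s$ from the root of one tree there are at most $\binom Js$ possible level sequences. For each sequence, the ratios $A_l/\bar A_j$ telescope to at most $8A_J$. The product of the level drops is at most $(J/s)^s\le\binom Js$.

Since $s\le b$, each tree has at most

$$8A_J\sum_{s=0}^b2^s\binom Js^4\le8A_J\,2^b(eJ/b)^{4b}$$

vertices. ∎

**Upper bound in Theorem 1.** For $\mathcal S_\mu$, take $J$ from Lemma 5. Both $\|x^*\|^2$ and $\sigma^2$ are at most $T+1$. So Proposition 4 gives an expected gap of at most $\varepsilon(T+1)$. Moreover,

$$\log\big(2^b(eJ/b)^{4b}\big)\le11\Lambda(b,J)\le11\Lambda(T,J)=O(\Lambda(T,K)),$$

and $J^2A_J=O(\varepsilon^{-2})$. Lemma 6 gives the claim.

For $\mathcal L$, use the Moreau envelope

$$\tilde f_v(z)=\min_{z'}\Big\{f_v(z')+\frac{|z-z'|^2}{2\varepsilon}\Big\}.$$

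It satisfies $f_v-\varepsilon/2\le\tilde f_v\le f_v$. Its gradient has norm at most 1, is $(1/\varepsilon)$-Lipschitz, and costs one proximal call. The costs $\varepsilon\tilde f_v$ form an instance of $\mathcal S_0$. Solving that instance to accuracy $\varepsilon^2/2$ per stage solves the original to accuracy $\varepsilon$, and its parameter $K$ is $\sqrt2/\varepsilon$. ∎

**Proof of Theorem 2.** As in [11], we compare with a window problem that has exact boundary data. Fix $t$. At each node $w$ whose stage differs from $t$ by more than $J$, replace $X_w$ by $\{x_w^*\}$ and start from $x^0_w=x^*_w$. The policy $x^*$ remains optimal. Proposition 4 still applies, since its proof does not use $0\in X_w$.

Run the original and modified iterations with the same samples. By induction, after $k$ iterations they agree on all stages within $J-k$ of $t$. In particular, their outputs at stage $t$ agree.

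In the modified problem, $\|x^0-x^*\|^2\le2J+1$. If $w^-$ is free, then $|G(x^0)_w|=|\nabla_1f_w(0,x_w^0)|\le2$, so $\sigma^2\le4(2J+1)$. Proposition 4 and the inequality $F(x)-F^*\ge\frac\mu2\|x-x^*\|^2$ give

$$\mathbb E|x^J_{v_t}-x^*_{v_t}|^2\le\frac{2(2J+1)}{\mu A_J}.$$

With $J$ from Lemma 5, the right side is at most $C\sqrt\varepsilon/\mu$ for an absolute constant $C\ge2$. Take $\varepsilon=(\mu\eta/C)^2$. The cost is $\exp(O(K+\log(1/\varepsilon)))$, and $K=O(\mu^{-1/2}\log(2/(\mu\eta)))$. ∎

## 4. Hiding a bit in a tree

We label a tree by unit vectors so that the root label determines a secret bit, while small sets of leaf labels reveal nothing about it.

**Lemma 7.** Let $n\ge4$ be a power of two, let $r,R\ge1$ be integers, and put $q=n^r$ and $b=rR$. For each secret $s\in\{0,1\}$ there is a random labeling of the complete $n$-ary tree of depth $b$ by unit vectors $u_v$. The labels have dimension at most $q(q+1)$, take finitely many values, and have the following properties.

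1. At each depth below $b$, the coordinates are split into $n$ fixed groups. Let $P_i$ be the restriction to group $i$. If $v$ is the $i$th child of $v^-$, then $w_v:=\sqrt nP_iu_{v^-}$ is a unit vector.
2. For $1\le t\le b$ there is a fixed finite set $\Gamma_t$ of pairs of unit vectors. It contains $(w_v,u_v)$ for every $v$ of depth $t$, and
$$\langle u,u'\rangle\le\langle w,w'\rangle\quad\text{for all }(w,u),(w',u')\in\Gamma_t.\tag{8}$$
3. Any two root labels belonging to different secrets are at distance at least 1.
4. The joint law of any set of fewer than $N_0:=(q/2R)^R$ leaf labels does not depend on $s$.

*Proof.* Identify the field $\mathbb F_q$ with $[n]^r$, and let $k=1+\lfloor q/2R\rfloor$.

*Symbols.* Give the root the symbol $s\in\mathbb F_q$. For $0\le j<R$, each node of depth $jr$ chooses a polynomial $\varphi$ of degree less than $k$. The coefficient of $X^{k-1}$ is the node's symbol, and the other coefficients are fresh independent uniform elements. The descendant reached by the $r$ digits $z\in\mathbb F_q$ receives the symbol $\varphi(z)$.

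*Vectors.* Let $e_*$ and $(e_a)_{a\in\mathbb F_q}$ be an orthonormal basis of $\mathbb R^{q+1}$. Put

$$\theta_j=\frac{R-j}{2R},\qquad E_j(a)=\sqrt{\theta_j}\,e_*+\sqrt{1-\theta_j}\,e_a.$$

Suppose $v$ is reached by digits $\omega\in[n]^l$, with $0\le l<r$, from a node of depth $jr$ with polynomial $\varphi$. Define

$$u_v=n^{-(r-l)/2}\big(E_{j+1}(\varphi(\omega z'))\big)_{z'\in[n]^{r-l}}.$$

A leaf with symbol $a$ has label $E_R(a)$. Grouping coordinates by the first digit of $z'$ gives property 1.

Write $\psi_j(\varphi)$ for the label when $l=0$. Distinct polynomials agree at no more than $k-1$ points. Hence for $\varphi\ne\varphi'$,

$$\langle\psi_j(\varphi),\psi_j(\varphi')\rangle\le\theta_{j+1}+\frac{k-1}q\le\theta_j.\tag{9}$$

Since $\theta_0=1/2$, this proves property 3.

If $t=jr$ with $0<j<R$, let $\Gamma_t$ consist of all pairs $(E_j(a),\psi_j(\varphi))$ in which $a$ is the coefficient of $X^{k-1}$ in $\varphi$. Then (8) follows from (9) and $\langle E_j(a),E_j(a')\rangle\ge\theta_j$. At all other depths $w_v=u_v$, and we take the pairs $(u,u)$ over all possible labels $u$. This proves property 2.

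*Privacy.* Consider the sharing scheme with $h$ rounds. We show by induction that the law of fewer than $k^h$ leaf symbols does not depend on the top symbol. The case $h=0$ is empty.

For $h\ge1$, at most $k-1$ of the $q$ subtrees below the first round contain $k^{h-1}$ or more of the chosen leaves. Given $\varphi$, the subtrees are independent. By induction, the law of the chosen leaves depends on $\varphi$ only through its values at those at most $k-1$ points. By interpolation, these values are independent and uniform whatever the coefficient of $X^{k-1}$ is. This completes the induction. Since $k^R\ge N_0$, property 4 follows. ∎

**Choice of parameters.** Given $n$ and an integer $b_0\ge1$, let $r$ be the smaller of $b_0$ and the least integer with $n^r\ge4b_0^2$. Let $R=\lfloor b_0/r\rfloor$. In either case $4R^2\le q\le4nb_0^2$. Therefore

$$b_0/2\le b\le b_0,\qquad N_0\ge q^{R/2}\ge n^{b_0/4},\qquad\text{dimension}\le20n^2b_0^4.\tag{10}$$

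## 5. Lower bounds

### 5.1 The instances

Take the complete $n$-ary scenario tree with uniform probabilities, and let $b\le T$. Divide the stages into $M=\lfloor(T+1)/(b+1)\rfloor$ consecutive blocks of $b+1$ stages. Leftover stages have zero cost and $X_v=\{0\}$.

Each block receives an independent uniform secret and an independent labeling from Lemma 7. The label of a node depends only on its block and on the digits drawn since the block began. Below, "depth" means depth within the block. No cost couples different blocks.

Let $X_v$ be the convex hull of $0$ and all possible labels at the depth of $v$. Define

$$h_t(w,y)=\max_{(w',u')\in\Gamma_t}\big(\langle u',y\rangle-\langle w',w\rangle\big).$$

In both constructions below, only the costs at depth $b$ depend on the labeling, and only through the node's own label. Both constructions satisfy, for suitable $\nu_0,\rho_0>0$,

$$F(x)-F^*\ge\frac{\nu_0}2\sum_{v\text{ of depth }0}p_v|x_v-\rho_0u_v|^2.\tag{11}$$

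We use the following identity, in which $vi$ denotes the $i$th child of $v$:

$$\frac1n\sum_{i=1}^n\sqrt nP_i^{\top}w_{vi}=u_v.\tag{12}$$

**Lipschitz costs.** Let $\alpha=1/(2\sqrt n)$. The cost at depth 0 is zero. For an $i$th child $v$ of depth $t\ge1$, put

$$f_v(x,y)=\alpha h_t(\sqrt nP_ix,y)-\mathbf 1_{t=b}\,\alpha\langle u_v,y\rangle.$$

This is polyhedral, with Lipschitz constant at most $\alpha(\sqrt{n+1}+1)\le1$.

By (8), $h_t(w_v,u_v)=0$. So the policy $x_v=u_v$ costs $-\alpha$ per block.

For any policy, let $\beta_t$ be the mean of $\langle u_v,x_v\rangle$ at depth $t$ of a given block. Bound $h_t$ below by its piece indexed by $(w_v,u_v)$, and use (12). The block then costs at least

$$\alpha\sum_{t=1}^b(\beta_t-\beta_{t-1})-\alpha\beta_b=-\alpha\beta_0.$$

For $|x|\le1=|u|$ we have $1-\langle u,x\rangle\ge\frac12|x-u|^2$. So (11) holds with $\nu_0=\alpha$ and $\rho_0=1$.

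**Smooth costs.** Let $\lambda=1/(4n)$. Choose amplitudes $0<\rho_0\le\dots\le\rho_b=1$ and numbers $\nu_0,\dots,\nu_b\in[\mu,\mu+\frac12]$. Put $\pi_0=0$ and $\pi_t=\lambda(\rho_t-\rho_{t-1})$ for $1\le t\le b$. We require

$$\pi_{t+1}=\pi_t+\nu_t\rho_t\qquad(0\le t<b),\tag{13}$$

and define $\pi_{b+1}$ by the same formula.

Let $Z_t$ be the convex cone $\{h_t\le0\}$. For an $i$th child $v$ of depth $t$, put

$$f_v(x,y)=\lambda\operatorname{dist}^2\big((\sqrt nP_ix,y),Z_t\big)+\frac{\nu_t-\mu}2|y|^2-\mathbf 1_{t=b}\,\pi_{b+1}\langle u_v,y\rangle.$$

At depth 0 the distance term is omitted. The gradient has Lipschitz constant at most $2\lambda n+\frac12=1$, and $\nabla_1f_v(0,0)=0$. So the instance is in $\mathcal S_\mu$.

We claim that $x_v^*=\rho_tu_v$ is optimal. The argument of the distance at this policy is

$$(\rho_{t-1}w_v,\rho_tu_v)=\frac{\rho_t+\rho_{t-1}}2(w_v,u_v)+\frac{\rho_t-\rho_{t-1}}2(-w_v,u_v).$$

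The first summand lies in $Z_t$ by (8). The second is an outward normal there, because the constraint indexed by $(w_v,u_v)$ is tight. So the first summand is the projection onto $Z_t$, and the gradient of $\lambda\operatorname{dist}^2(\cdot,Z_t)$ is $\pi_t(-w_v,u_v)$. By (12) and (13),

$$\nabla F(x^*)_v=(\pi_t+\nu_t\rho_t-\pi_{t+1})u_v=0.$$

This proves the claim. Inequality (11) follows because $F(x)-\frac{\nu_0}2\sum_{\text{depth }0}p_v|x_v|^2$ is convex.

### 5.2 From secrecy to suboptimality

Put $\zeta=\nu_0\rho_0^2/8$.

**Lemma 8.** If $\zeta>16b\varepsilon$, then $N(T,\varepsilon)\ge N_0/(8b)$.

*Proof.* Turn the first decision in block $j$ into a guess of that block's secret, by choosing the nearest point $\rho_0u$ over all possible root labels $u$. By property 3, a wrong guess means that the decision is at distance at least $\rho_0/2$ from the true point. By (11), the expected gap is at least $\zeta$ times the expected number of wrong guesses.

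Let $Q_j$ be the number of leaf labels of block $j$ inspected before that decision. Fix the algorithm's randomness, the realized path, and the other blocks' labelings. Up to that decision, the algorithm is then a decision tree querying leaf labels of block $j$.

By property 4, each branch with fewer than $N_0$ queries has the same probability under both secrets. The branch determines the guess. Hence

$$\Pr(\text{guess }j\text{ is wrong})\ge\tfrac12\Pr(Q_j<N_0)\ge\tfrac12\big(1-\mathbb EQ_j/N_0\big).\tag{14}$$

Note that $M\ge(T+1)/(4b)$. With at most $N_0/(8b)$ inspections per stage, we have $\sum_jQ_j\le MN_0/2$. The expected gap is then at least $\zeta M/4>\varepsilon(T+1)$. Some fixed instance therefore violates the required guarantee. ∎

### 5.3 Lower bound in Theorem 1

**Step 1: the term $\log(1/\varepsilon)$.** Take $r=R=b=1$, so that $N_0=n/2$. In the smooth case take

$$\nu_0=\nu_1=\mu+\tfrac12,\qquad\rho_0=\frac\lambda{\lambda+\nu_0}\ge\frac1{8n},$$

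which satisfy (13). In both classes $\zeta\ge1/(1024n^2)$.

Let $n$ be the largest power of two strictly below $1/(128\sqrt\varepsilon)$. For small $\varepsilon_0$ we have $n\ge4$, and Lemma 8 gives $N\ge n/16$. After decreasing $\varepsilon_0$ if necessary,

$$\log N(T,\varepsilon)\ge\tfrac14\log(1/\varepsilon).\tag{15}$$

The dimension is at most $n(n+1)\le1/\varepsilon$.

**Step 2: long blocks.** Let $c=1/300$. We claim that Lemma 8 applies whenever

$$\max(b,H)\sqrt n\le cK.\tag{16}$$

For $\mathcal L$ this is immediate, since $\zeta=1/(16\sqrt n)$.

For $\mathcal S_\mu$, put $\gamma=\sqrt{n(\mu+\varepsilon)}/(4c)$. By (16), $\gamma\le1/4$ and $\gamma b\le H/4$. Choose

$$\rho_t=e^{-\gamma(b-t)},\qquad\nu_0=\lambda(e^\gamma-1),\qquad\nu_t=\lambda(e^\gamma+e^{-\gamma}-2)\quad(t\ge1).$$

These satisfy (13). They are admissible because, for all $t$,

$$\frac12\ge\nu_t\ge\lambda\gamma^2=\frac{\mu+\varepsilon}{64c^2}\ge\mu.$$

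Using $\nu_0\ge\lambda\gamma$ and $\gamma b\le e^{2\gamma b}$, we obtain

$$\frac\zeta{16b}\ge\frac{\lambda\gamma^2e^{-2\gamma b}}{128\,\gamma b}\ge\frac{(\mu+\varepsilon)e^{-H}}{8192c^2}\ge\frac\varepsilon{8192\,e\,c^2}>\varepsilon.$$

This proves the claim.

**Step 3: choosing $n$ and $b$.** We show that, for an absolute constant $C$,

$$\log N(T,\varepsilon)\ge\frac c{24}\Lambda(T,K)-C\log\frac1\varepsilon.\tag{17}$$

If $cK<2H$, this is trivial, since $\Lambda\le K$ and $H=O(\log(1/\varepsilon))$. Otherwise put

$$b_0=\min(T,\lfloor cK/2\rfloor)\ge1,\qquad Y=\frac{cK}{\max(b_0,H)}\ge2.$$

Let $\sqrt n$ be the largest power of two not exceeding $Y$. Then $n\ge4$ and $n\ge Y$. Choose $r$ and $R$ as in (10). Condition (16) holds, and the dimension is at most $20(cK)^4\le\varepsilon^{-4}$. Lemma 8 gives

$$\log N\ge\frac{b_0}4\log Y-\log(8b_0)\ge\frac{b_0}4\log\frac{cK}{b_0}-\frac H4-\log(8b_0).$$

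The last two terms are $O(\log(1/\varepsilon))$. For the first term there are two cases.

- If $b_0=T$, then $cK/T\ge2$, so $b_0\log(cK/b_0)\ge\frac12\Lambda(T,cK)\ge\frac c2\Lambda(T,K)$.
- Otherwise $cK/4\le b_0\le cK/2$, so $b_0\log(cK/b_0)\ge cK/6\ge\frac c6\Lambda(T,K)$.

This proves (17). Adding a sufficiently large multiple of (15) to (17) completes the proof of Theorem 1. ∎

### 5.4 Proof of Theorem 3

Use the Lipschitz instance, for which $\zeta=1/(16\sqrt n)$. If $\zeta>\delta$, then by (11) a $\delta$-optimal root decision reveals the first secret. By the first inequality in (14), an algorithm that always inspects fewer than $N_0$ nodes succeeds with probability at most $1/2$.

For (a), take $r=1$ and $R=T$, and let $n$ be the largest power of two strictly below $1/(256\delta^2)$. Then

$$N_0=(n/2T)^T\ge(1024\,T\delta^2)^{-T},$$

and the dimension is at most $n(n+1)\le\delta^{-4}$. For (b), take $n=4$ and $b_0=T$ in (10).

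The matching upper bound in (a) is a variant of known methods [4, 9]. Run $I$ projected stochastic subgradient steps in policy space, with one fresh child per node and step. The stochastic subgradients have norm at most $2\sqrt{T+1}$, and $\|x^*\|\le\sqrt{T+1}$. The standard bound gives an expected gap of at most $2(T+1)/\sqrt I$ for the averaged iterate.

Take $I=\lceil36(T+1)^2/\delta^2\rceil$. By Markov's inequality, the root decision is $\delta$-optimal with probability at least $2/3$. It depends only on a sampled tree with at most $I$ children per node. This tree has at most $2I^T=O_T(\delta^{-2T})$ nodes. ∎

## 6. Scope

The upper bounds allow arbitrary convex constraints within a stage. Constraints linking two stages are covered only when they are replaced by Lipschitz or smooth penalties. The lower bounds hold for any larger class that also allows such constraints.

The lower bounds count samples. The costs that the algorithm knows in advance may have exponentially many affine pieces. The dimension of the hard instances grows polynomially, and we do not determine the complexity in a fixed dimension.
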